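\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{On the Ranks of\\Mordell Curves over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\half{{\textstyle\frac{1}{2}}}
\def\qtr{{\textstyle\frac{1}{4}}}
\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cM{\mathcal{M}}
\def\rank{\mathop{\rm rank}\nolimits}
\def\pair#1#2{\langle #1,#2\rangle}
\let\eps=\epsilon
\let\tild=\widetilde

\begin{document}
\maketitle

\begin{abstract}
We exhibit an elliptic curve over $\CC(t)$ of rank at least $76$. Thus the
value $68$, found by Shioda in 1992, is not the maximum. The curve is
$y^2=x^3+f(t)$ for an explicit integer polynomial $f$ of degree $216$, and
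its rank over the function field of $s^2=t^3+1$ is at least $144$. The
first points correspond to an identity of Maley, Robbins, and Roskies for cyclic
polygons, which for flat triangles and quadrilaterals expresses a polynomial
as a square minus a cube. A group of noncommuting translations produces the
others. The proof is elementary and requires no machine computation.
\end{abstract}

\section{Introduction}\label{s:intro}

Bachet showed in 1621 how one rational solution of the equation
$$\cE_F:\quad y^2=x^3+F$$
leads to another. These equations are now called \emph{Mordell curves}, and
Bachet's rule is doubling in the group of points. If we replace $\QQ$ by the
field $\CC(t)$ of rational functions, then the points of $\cE_F$, or of any
elliptic curve, form a finitely generated group unless the curve is
isomorphic over $\CC(t)$ to one with constant coefficients
\cite{lang-neron}. It is an old problem to decide how large the rank of this
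group can be; see \cite[Chapter~13]{schuett-shioda}.

In positive characteristic there is no bound, by theorems of Tate and
Shafarevich \cite{tate-shafarevich} and Ulmer \cite{ulmer}. Over $\CC(t)$,
large ranks have been obtained by substituting a high power of $t$ into a
simple equation. Stiller \cite{stiller} reached $56$ in this way, and a few
years later Shioda did better.

\begin{theorem}[Shioda \cite{shioda}]\label{t:shioda}\sl
The curve $y^2=x^3+t^{360}+1$ has rank $68$ over $\CC(t)$.
\end{theorem}

Chahal, Meijer, and Top \cite{c-m-t} explained much of this rank by pulling
back points from rational elliptic surfaces. Heijne \cite{heijne} proved
that $68$ is the maximum for Delsarte surfaces, which are those defined by
equations with four terms. To our knowledge, it has remained open whether
any nonconstant elliptic curve over $\CC(t)$ has rank greater than $68$.

We show that one does. Starting from $A_0=t$ and $B_0=1$, make the
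substitutions
\begin{equation}\label{e:subs}
\begin{aligned}
A_{j+1}&=A_j^3+4B_j^3, & B_{j+1}&=-3A_j^2B_j \qquad (j=0,1,2),\\
A_4&=A_3^4-8A_3B_3^3, & B_4&=4B_3(A_3^3+B_3^3),
\end{aligned}
\end{equation}
and put
\begin{equation}\label{e:f}
f=A_4^2+2A_4B_4-2B_4^2 .
\end{equation}
This is a monic polynomial of degree $216$ with integer coefficients.

\begin{theorem}\label{t:main}\sl
The polynomial $f$ has distinct roots, and the curve $y^2=x^3+f(t)$ has rank
at least $76$ over $\CC(t)$.
\end{theorem}

The same curve has many more points over a quadratic extension of genus one.

\begin{theorem}\label{t:genusone}\sl
The curve $y^2=x^3+f(t)$ has rank at least $144$ over the function field of
the curve $\cB:\ s^2=t^3+1$.
\end{theorem}

Our first points have a counterpart in plane geometry. To compute areas of cyclic
polygons, Maley, Robbins, and Roskies \cite{m-r-r} split a generating
function for the squared side lengths according to a reflection. The
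symmetric variables contribute a square, and the antisymmetric variables a
linear factor times a square. In \S\ref{s:identity} we observe that for a
flat triangle or quadrilateral the second contribution is a cube, so that
their identity is a point on a Mordell curve. In \S\ref{s:conseq} we count
these points and deduce that $\cE_F$ has rank at least $4$ for a cubic $F$
and at least $6$ for a quartic. These two ranks are well known
\cite{oguiso-shioda}; the identity gives a direct proof, together with
formulas for the points.

The new step is to fit many copies of these small groups into one curve.
In Shioda's example the roots of $F$ are equally spaced on a circle. We place
them instead at the points of a triangular lattice. The translations of the
lattice act on the curve, but as we explain in \S\ref{s:symmetry}, they
commute only up to sixth roots of unity. This is the commutation rule of
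Mumford's theta groups \cite{mumford}, and it forces the translates of a
point to span a large group. Base change along isogenies was studied by
Silverman \cite{silverman-towers}, who sought upper bounds for the rank. In
\S\ref{s:rank} we find $144$ independent points and split their span by a
reflection. The symmetric part has rank $76$. Finally, \S\ref{s:formulas}
derives equations (\ref{e:subs}) and (\ref{e:f}), and \S\ref{s:special}
passes to number fields.

\section{The Polygon Identity}\label{s:identity}

Consider a triangle or cyclic quadrilateral with sides $a_1,\dots,a_n$, area
$K$, and circumradius $r$. For these polygons, the main identity of
\cite{m-r-r} reads
$$\prod_{i=1}^n(1-a_i^2X)=\qtr E(r^2X)^2+4K^2X^2-16K^2r^2X^3,$$
where $E$ is a polynomial of degree at most $n/2$. Now let the polygon
flatten, so that a signed sum of its sides tends to zero. Then $K$ tends to
zero, but $Kr$ need not: for a triangle, $4Kr=a_1a_2a_3$. In the limit only
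a square and a cube remain.

We need this limiting case for complex side lengths. A reflection argument
like that of \cite{m-r-r} proves it directly.

\begin{lemma}[Polygon Identity]\label{l:identity}\sl
Let $n\in\{3,4\}$, and let $a_1,\dots,a_n$ be complex numbers with sum zero
and elementary symmetric functions $e_j$, where $e_4=0$ if $n=3$. Then
$$\prod_{i=1}^n(1-a_i^2X)=(1+e_2X+e_4X^2)^2-e_3^2X^3 .$$
\end{lemma}

\begin{proof}
Since $e_1=0$, the parts of $\prod(1-a_iz)$ that are symmetric and
antisymmetric under $z\mapsto-z$ are $1+e_2z^2+e_4z^4$ and $-e_3z^3$.
Multiply the polynomial by its reflection and put $X=z^2$.
\end{proof}

In our application the squares $a_i^2$ are given and the signs are free. Let
$\sigma_j$ be the elementary symmetric functions of the $a_i^2$. The product
of the sums $a_1\pm a_2\pm\cdots\pm a_n$ over all choices of sign is
\begin{equation}\label{e:flat}
\begin{cases}
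\sigma_1^2-4\sigma_2,&\text{if $n=3$,}\\
(\sigma_1^2-4\sigma_2)^2-64\sigma_4,&\text{if $n=4$.}
\end{cases}
\end{equation}
These are the polynomials of Heron and Brahmagupta evaluated at $K=0$.
Whenever (\ref{e:flat}) vanishes, the signs can be chosen so that
Lemma~\ref{l:identity} applies.

\section{Consequences of the Polygon Identity}\label{s:conseq}

Throughout this section, $F(t)=\prod_{i=1}^n(t-t_i)$ is a polynomial of
degree $n\in\{3,4\}$ with distinct roots. Given a number $c$ with
$F(c)\ne0$, take
$$a_i^2=\frac1{t_i-c},\qquad X=t-c,$$
so that $\prod(1-a_i^2X)=F(t)/F(c)$. Taylor's formula gives
$\sigma_1=-F'(c)/F(c)$ and $\sigma_2=F''(c)/(2F(c))$, and also
$\sigma_4=1/F(c)$ if $n=4$. Put $Q=2FF''-(F')^2$. Then (\ref{e:flat})
vanishes exactly when $c$ is a root of
$$M=\begin{cases}Q,&\text{if $n=3$,}\\ Q^2-64F^3,&\text{if $n=4$.}\end{cases}$$
No root of $F$ is a root of $M$, because $F'$ does not vanish there.

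For each root $c$ of $M$, Lemma~\ref{l:identity} says that
\begin{equation}\label{e:points}
x=\sqrt[3]{F(c)e_3^2}\;X,\qquad y=\sqrt{F(c)}\;(1+e_2X+e_4X^2)
\end{equation}
is a point of $\cE_F$. We have $e_3\ne0$, since $F$ is not a square. The
choices of the radicals therefore give six distinct points. Different values
of $c$ give different points, because $c$ is the zero of $x$.

\begin{corollary}\label{c:count}\sl
There are at least $24$ points of the form (\ref{e:points}) if $n=3$, and at
least $48$ if $n=4$.
\end{corollary}

\begin{proof}
We count the distinct roots of $M$, using the relation $Q'=2FF'''$. If
$n=3$, then $M$ has degree $4$ and $M'=12F$, so its four roots are simple.

If $n=4$, translate $t$ so that $F=t^4+pt^2+qt+m$. Because $F$ is not a
square, $q$ and $4m-p^2$ are not both zero. We have $M'=96F\,(tQ-2FF')$, and
expansion gives
$$tQ-2FF'=6qt^4+4(4m-p^2)t^3-6pqt^2-3q^2t-2qm .$$
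Hence $M$ has degree at least $8$. At a multiple root $c$ we would have
$cQ=2FF'$ and $Q^2=64F^3$. These imply $(F')^2=16c^2F$, and hence
$Q=(8c^2+4p)F$. Substituting this value in the first equation gives $q=0$.
Substituting it in the second gives $F(c)=(c^2+p/2)^2$, so that $4m=p^2$.
This is a contradiction, so $M$ has at least eight distinct roots.
\end{proof}

To turn the number of points into a rank, we use Minkowski's remark that the
shortest vectors of a lattice are, up to sign, distinct modulo $2$. Let
$\omega=e^{2\pi i/3}$ and $\zeta=e^{\pi i/3}=1+\omega$. The points of any
Mordell curve form a module over $\ZZ[\zeta]$, with $\zeta$ acting by
$(x,y)\mapsto(\zeta^2x,\zeta^3y)$.

\begin{corollary}\label{c:seeds}\sl
The rank of $\cE_F$ over $\CC(t)$ is at least $4$ if $n=3$, and at least $6$
if $n=4$.
\end{corollary}

\begin{proof}
For a nonzero point $P=(x,y)$, let $d(P)$ be the degree of the rational
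function $x^3/F$, and put $d(0)=0$. Then $d(P)$ is also the degree of the map
$\phi_P=(x/w^2,\,y/w^3)$ from the curve $w^6=F(t)$ to the constant curve
$\cE_1$, since $t$ and $x^3$ have degree $6$ on these two curves. If $\kappa$
is an invariant differential on $\cE_1$, then $\phi_P^*\kappa$ is additive in
$P$, and $\deg\phi_P$ is proportional to the integral of
$\phi_P^*\kappa\wedge\overline{\phi_P^*\kappa}$. Thus $d$ is a quadratic form.

The function $x$ cannot vanish at a root of $F$, for then $y^2$ would have a
simple zero. So $x^3/F$ has a pole at every root, and $d(P)\ge n$ for all
$P\ne0$. In particular there is no torsion. The points (\ref{e:points}) have
$d(P)=n$.

Let $J$ be the group they generate. Suppose that two of them, $P$ and $P'$,
are congruent modulo $2J$ and that $P\ne\pm P'$. Then $P+P'$ and $P-P'$ are
nonzero elements of $2J$, which gives the contradiction
$$8n\le d(P+P')+d(P-P')=2d(P)+2d(P')=4n .$$
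By Corollary~\ref{c:count}, therefore, $J/2J$ has at least $12$ elements if
$n=3$ and at least $24$ if $n=4$. The rank of $J$ is accordingly at least $4$
or $5$, and it is even because $J$ is a $\ZZ[\zeta]$-module.
\end{proof}

\section{A Curve with Many Symmetries}\label{s:symmetry}

It is convenient to collect all our points on a single curve. Let
$\Lambda=\ZZ[\omega]$, and let $\theta(z)$ be the Weierstrass sigma function
of $\Lambda$, an entire function with simple zeros on $\Lambda$ and no others.
We work with the curve
$$\cE_\theta:\quad y^2=x^3+\theta(z)$$
over the field $\cM$ of meromorphic functions on $\CC$. The group
$V=\cE_\theta(\cM)\otimes\QQ$ is a vector space over $\QQ(\zeta)$. All
dimensions and traces below are taken over this field, so one dimension
counts for two in the rank.

A \emph{motion} is a map $\gamma(z)=uz+\lambda$, where $\lambda\in\Lambda$
and $u$ belongs to the group $\mu_6$ of sixth roots of unity. The function
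$\theta(\gamma z)/\theta(z)$ is entire and has no zeros, so it has six entire
sixth roots $\eps(z)$. Each defines a \emph{lift}
$$(z,x,y)\longmapsto\bigl(\gamma z,\ \eps(z)^2x,\ \eps(z)^3y\bigr)$$
of $\gamma$ that preserves the equation of $\cE_\theta$. The lifts of all
motions form a group $G$, which acts linearly on $V$ by transforming the
graphs of points. The lifts of the identity form a central subgroup $\mu_6$,
which acts by scalar multiplication.

Write $T_\lambda$ for any lift of the translation by $\lambda$, and put
$[g,h]=ghg^{-1}h^{-1}$. Let $\pair{\cdot}{\cdot}$ be the alternating form on
$\Lambda$ with $\pair1\omega=1$. It is unimodular, and
$\pair{\alpha\lambda}{\nu}=\pair{\lambda}{\bar\alpha\nu}$ for
$\alpha\in\Lambda$. The quasiperiodicity of $\theta$ and Legendre's relation
\cite[Chapter~XX]{w-w} state that
$$\theta(z+\lambda)=\pm e^{\eta(\lambda)(z+\lambda/2)}\theta(z),\qquad
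\eta(\lambda)\nu-\eta(\nu)\lambda=2\pi i\pair\lambda\nu$$
for an additive function $\eta$ on $\Lambda$. Thus the multiplier $\eps$ of
$T_\lambda$ is a constant times $e^{\eta(\lambda)z/6}$. Comparing the
multipliers of $T_\lambda T_\nu$ and $T_\nu T_\lambda$, we get
\begin{equation}\label{e:comm}
[T_\lambda,T_\nu]=\zeta^{\pair\lambda\nu}.
\end{equation}

The reflection $z\mapsto2p-z$ in a point $p\in\half\Lambda\setminus\Lambda$
has a distinguished lift $\iota_p$, the one with $\eps(p)=1$. Evaluating
multipliers at the fixed point shows that
\begin{equation}\label{e:iota}
\iota_p^2=1,\qquad g\,\iota_p\,g^{-1}=\iota_{\gamma p}\quad
\text{if $g$ lifts $\gamma$.}
\end{equation}

Curves over $\CC(t)$ arise from $\cE_\theta$ as quotients. Put
$\delta=1-\omega$, so that $\delta\bar\delta=3$ and
$\delta\Lambda=\bar\delta\Lambda$. For each row of the following table, let
$\Gamma_n$ be the group of motions generated by the translations in $L_n$ and
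the rotations of order $e$ about $c$.
$$\begin{array}{c|c|c|c|c|c}
n& L_n&[\Lambda:L_n]&e&c&\text{centers of rotation}\\ \hline
3&6\ZZ+\omega\ZZ&6&2&(1+\omega)/2&\half+3\ZZ+\half\omega\ZZ\\
4&2\delta\Lambda&12&3&1/\delta&1/\delta+2\Lambda\\
216&12\delta\Lambda&432&2&1/2&\half+6\delta\Lambda
\end{array}$$
In each case $[\Lambda:L_n]=en$ is divisible by $6$, and no center of
rotation lies in $\Lambda$.

Let $\wp$ be the Weierstrass function of $L_n$. Take $t$ to be a nonzero
constant multiple of $\wp(z-c)$ if $e=2$, or of $\wp'(z-c)$ if $e=3$. This
function is invariant under $\Gamma_n$ and has degree $e$ on $\CC/L_n$, so it
identifies $\CC/\Gamma_n$ with the Riemann sphere. It is unramified on
$\Lambda$, where it takes $n$ distinct finite values. Let $F_n$ be the monic
polynomial of degree $n$ with these values as its roots. Then $F_n(t(z))$ has
simple zeros on $\Lambda$, poles of order $en$ on $c+L_n$, and no other zeros
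or poles.

\begin{lemma}\label{l:descent}\sl
For each row of the table, there is a subgroup $\tild\Gamma_n\subset G$ that
maps isomorphically onto $\Gamma_n$ and has the following properties, where
$\tild L_n$ denotes its subgroup over $L_n$.
\begin{enumerate}
\item[(i)] The rank of $\cE_{F_n}$ is $2\dim V^{\tild\Gamma_n}$ over $\CC(t)$,
and $2\dim V^{\tild L_n}$ over the function field of $\CC/L_n$.
\item[(ii)] If $e=2$ and $p$ is a center of rotation, then $\tild\Gamma_n$
contains $\iota_p$, unless $n=3$ and $p\in c+L_3$, in which case it contains
$-\iota_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The divisor of $\theta(z)/F_n(t(z))$ is divisible by $6$, so this function is
$v(z)^6$ for some $v\in\cM$. Lift $\gamma\in\Gamma_n$ by the multiplier
$\eps(z)=v(\gamma z)/v(z)$. These lifts form a group $\tild\Gamma_n$. The map
$(x,y)\mapsto(v^2x,v^3y)$ is an isomorphism from $\cE_{F_n}(\cM)$ to
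$\cE_\theta(\cM)$, and the image of $(x,y)$ is fixed by the lift of $\gamma$
exactly when $x$ and $y$ are invariant under $\gamma$. Taking invariants of a
finitely generated group commutes with tensoring by $\QQ$, so (i) follows.

For the reflection in $p$ we have $\eps(p)=(-1)^j$, where $j$ is the order of
$v$ at $p$. This order is $en/6$ on $c+L_n$ and zero elsewhere. Since $en/6$
is $1$ for $n=3$ and $72$ for $n=216$, we obtain (ii).
\end{proof}

We shall separate points of different origin by their behavior under long
translations. Let $Z\subset G$ be the group of lifts of translations in
$6\Lambda$. By (\ref{e:comm}), it commutes with every $T_\lambda$. Call a
character $\chi:Z\to\mu_6$ a \emph{type} if it is the identity on $\mu_6$,
and let $V_\chi$ be the subspace on which $Z$ acts by $\chi$. The sum of the
$V_\chi$ is direct. The group $G$ permutes the types by conjugation, with
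$gV_\chi=V_{g\chi}$, and $g\chi$ depends only on the rotational part
$u\in\mu_6$ of $g$. The next lemma lets us compute stabilizers.

\begin{lemma}\label{l:types}\sl
Let $u\in\{-1,\omega\}$, and let $g$ lift a motion $z\mapsto uz+\nu$ with
$\nu\notin(1-u)\Lambda$. Suppose that a type $\chi$ is fixed by $g$ and
satisfies
\begin{equation}\label{e:adapted}
\chi([T_\lambda,g])=1\qquad\text{for all }\lambda\in6(1-u)^{-1}\Lambda .
\end{equation}
Then the stabilizer of $\chi$ in $\mu_6$ is generated by $u$.
\end{lemma}

The commutator in (\ref{e:adapted}) lifts the translation by $(1-u)\lambda$,
so it does belong to $Z$.

\begin{proof}
The subgroup generated by $u$ has prime index in $\mu_6$, so we need only
exclude the possibility that all of $G$ fixes $\chi$. In that case
(\ref{e:adapted}) would hold for every conjugate of $g$. Conjugating by a
lift of $z\mapsto\zeta z$ gives a lift of $z\mapsto uz+\zeta\nu$, which has
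the form $T_{\omega\nu}\,g$. By (\ref{e:comm}),
$$[T_\lambda,\,T_{\omega\nu}\,g]=\zeta^{\pair{\lambda}{\omega\nu}}\,[T_\lambda,g].$$
Hence $6$ would divide $\pair{\lambda}{\omega\nu}$ for every
$\lambda\in6(1-u)^{-1}\Lambda$. By unimodularity, this means that
$\omega\nu\in(1-\bar u)\Lambda=(1-u)\Lambda$, contrary to hypothesis.
\end{proof}

\section{Rank Calculations}\label{s:rank}

We now build two subspaces of $V$, one from the triangles and one from the
quadrilaterals. Throughout, $\iota=\iota_{1/2}$ and $T=T_1$.

\begin{proposition}\label{p:triangle}\sl
There is an $\iota$-stable subspace $Y_3\subset V$ of dimension $36$ on which
$\iota$ has trace $4$. It lies in the sum of three spaces $V_\chi$ whose
types have stabilizer $\{\pm1\}$.
\end{proposition}

\begin{proof}
By Corollary~\ref{c:seeds} and Lemma~\ref{l:descent}, there is a subspace $U$
of dimension $2$ fixed pointwise by $\tild\Gamma_3$. Since
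$6\Lambda\subset L_3$, we have $Z=\mu_6\times(Z\cap\tild L_3)$. Thus
$U\subset V_\chi$, where $\chi$ is the type that is trivial on
$Z\cap\tild L_3$.

For $\lambda\in3\Lambda$, the point $\half+\lambda$ is a center of rotation of
$\Gamma_3$ and is not congruent to $c=(1+\omega)/2$ modulo $\Lambda$. Hence
$\tild\Gamma_3$ contains $\iota_{1/2+\lambda}$. In particular it contains
$\iota$, so $\iota$ fixes $\chi$. By (\ref{e:iota}) it also contains
$[T_\lambda,\iota]=\iota_{1/2+\lambda}\,\iota$. Lemma~\ref{l:types} now shows
that $\chi$ has stabilizer $\{\pm1\}$.

The lift of the translation by $\omega$ in $\tild L_3$ acts on $T^jU$ as the
scalar $\zeta^{-j}$, by (\ref{e:comm}). Therefore the sum
$$W=U\oplus TU\oplus\cdots\oplus T^5U\subset V_\chi$$
is direct and has dimension $12$. Since $T^6\in Z$, the space $T^jU$ depends
only on $j$ modulo $6$, and $W$ is stable under all lifts of translations.
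Also $\iota T^jU=T^{-j}U$, so $W$ is stable under every $\iota_p$.

By (\ref{e:iota}), the trace of $\iota_p$ on $W$ depends only on $p$ modulo
$\Lambda$. There are three cases.
\begin{itemize}
\item If $p=\half$, then $\iota_p$ preserves only the summands $U$ and $T^3U$.
Its action on $T^3U$ is conjugate to that of $\iota_{p-3}$ on $U$. Both
$\iota_p$ and $\iota_{p-3}$ lie in $\tild\Gamma_3$, so the trace is $2+2=4$.
\item If $p=(1+\omega)/2$, the same two summands are preserved. This time
$\tild\Gamma_3$ contains $-\iota_p$ and $\iota_{p-3}$, so the trace is
$-2+2=0$.
\item If $p=\omega/2$, then $\iota_p$ is a scalar times
$T^{-1}\iota_{(1+\omega)/2}$ and sends $T^jU$ to $T^{-1-j}U$. No summand is
preserved, so the trace is $0$.
\end{itemize}

Let $R$ lift $z\mapsto\omega z$. The spaces $W$, $R^{-1}W$, and $R^{-2}W$
belong to three distinct types, so their sum $Y_3$ has dimension $36$. The
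action of $\iota$ on $R^{-j}W$ is conjugate to that of $\iota_{\omega^j/2}$
on $W$. As $j$ runs through $0,1,2$, each of the three cases occurs once, and
the total trace is $4$.
\end{proof}

\begin{proposition}\label{p:quad}\sl
There is an $\iota$-stable subspace $Y_4\subset V$ of dimension $36$ on which
$\iota$ has trace $0$. It lies in the sum of two spaces $V_\psi$ whose types
have stabilizer $\{1,\omega,\omega^2\}$.
\end{proposition}

\begin{proof}
Now Corollary~\ref{c:seeds} and Lemma~\ref{l:descent} give a subspace $U$ of
dimension $3$ fixed pointwise by $\tild\Gamma_4$. Again $6\Lambda\subset L_4$,
so $U\subset V_\psi$, where $\psi$ is the type that is trivial on
$Z\cap\tild L_4$. Let $S\in\tild\Gamma_4$ lift the rotation
$z\mapsto\omega z+1$. It fixes $\psi$. For $\lambda$ in
$6\delta^{-1}\Lambda=L_4$, the lift $T_\lambda$ is a scalar times an element
of $\tild L_4$, so $[T_\lambda,S]\in\tild L_4$. By Lemma~\ref{l:types}, the
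stabilizer of $\psi$ is $\{1,\omega,\omega^2\}$.

We claim that $U\cap T_\delta U=0$. A vector in the intersection is fixed by
$S$ and by $T_\delta ST_\delta^{-1}$. It is therefore fixed by
$h=[T_\delta,S]$, which lifts the translation by $\delta^2$, and by
$ShS^{-1}$, which lifts the translation by $\omega\delta^2$. The commutator
of these two lifts is
$$\zeta^{\pair{\delta^2}{\omega\delta^2}}=\zeta^9=-1,$$
so the vector is zero.

Thus $U'=U\oplus T_\delta U$ has dimension $6$. The group $\tild L_4$ fixes
it pointwise, because $\pair{2\delta\lambda}{\delta}=6\pair\lambda1$. The lift
of the translation by $2\delta$ in $\tild L_4$ then acts on $T^jU'$ as
$\zeta^{\pair{2\delta}{j}}=\omega^j$. Hence
$$W=U'\oplus TU'\oplus T^2U'\subset V_\psi$$
has dimension $18$. Since $\iota\psi\ne\psi$, the sum $Y_4=W+\iota W$ is
direct. The involution $\iota$ exchanges its two summands, so its trace is
zero.
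\end{proof}

It remains to check that both subspaces come from $\cE_{F_{216}}$.

\begin{proposition}\label{p:rank}\sl
The curve $\cE_{F_{216}}$ has rank at least $144$ over the function field of
$\CC/L_{216}$, and at least $76$ over $\CC(t)$.
\end{proposition}

\begin{proof}
The types in Propositions \ref{p:triangle} and~\ref{p:quad} have different
stabilizers, so $Y=Y_3+Y_4$ is a direct sum. It has dimension $72$, and
$\iota$ has trace $4$ on it.

By Lemma~\ref{l:descent}(ii), the group $\tild\Gamma_{216}$ is generated by
$\iota$ and $\tild L_{216}$, and the elements of $\tild L_{216}$ are
$$\iota_{1/2+\lambda}\,\iota=[T_\lambda,\iota],\qquad\lambda\in6\delta\Lambda .$$
Here $T_\lambda\in Z$, so for any type $\chi$ this element acts on $V_\chi$
as the scalar $\chi(T_\lambda)/(\iota\chi)(T_\lambda)$. For the three types in
$Y_3$ we have $\iota\chi=\chi$, and the scalar is $1$. For the two types in
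$Y_4$, the quotient $\chi/\iota\chi$ is a character of $Z/\mu_6=6\Lambda$
that is invariant under multiplication by $\omega$. It is therefore trivial
on $(1-\omega)6\Lambda=6\delta\Lambda$, and again the scalar is $1$.

Thus $\tild L_{216}$ fixes $Y$ pointwise. The part of $Y$ that is symmetric
under $\iota$ has dimension $(72+4)/2=38$, and it is fixed by all of
$\tild\Gamma_{216}$. Lemma~\ref{l:descent}(i) gives ranks of at least
$2\cdot72$ and $2\cdot38$.
\end{proof}

\section{Explicit Formulas}\label{s:formulas}

To finish the proofs we identify $F_{216}$ with the polynomial $f$ of
(\ref{e:f}). The curve $\cB:\ s^2=t^3+1$ has complex multiplication by
$\ZZ[\omega]$, and the addition law gives
\begin{equation}\label{e:lattes}
t(\sqrt{-3}\,P)=-\frac{t^3+4}{3t^2},\qquad
t(2P)=\frac{t^4-8t}{4(t^3+1)}=\frac{(t^2+2t-2)^2}{4(t^3+1)}-1,
\end{equation}
where $t=t(P)$ on the right.

\begin{proof}[Proof of Theorems \ref{t:main} and~\ref{t:genusone}]
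Let $\alpha=4(\sqrt{-3})^3$, so that $L_{216}=\alpha\Lambda$. Choose an
isomorphism of elliptic curves $\CC/L_{216}\to\cB$. The automorphisms of
$\cB$ permute its three points of order $2$ transitively, so we may assume
that $\alpha/2$ maps to $P_0=(-1,0)$. Let $P$ be the image of $z-\half$. Then
$t(P)$ is a constant multiple of $\wp(z-\half)$, and we use it as the
function $t$ of \S\ref{s:symmetry}.

The condition $z\in\Lambda$ is equivalent to $\alpha P=P_0$. Comparing
(\ref{e:subs}) with (\ref{e:lattes}), we see that $A_4/B_4$ is the
$t$-coordinate of $(\alpha/2)P$. If $\alpha P=P_0$, this coordinate is a root
of $t^2+2t-2$ by (\ref{e:lattes}), and so $f(t(P))=0$. Thus $f$ vanishes at
all $216$ distinct roots of $F_{216}$. Each $A_j$ is monic of degree
$\deg B_j+1$, and $\deg A_4=108$, so $f$ is monic of degree $216$. Hence
$f=F_{216}$, and both theorems follow from Proposition~\ref{p:rank}.
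\end{proof}

The antisymmetric part of $Y$ has dimension $34$. It shows that the quadratic
twist $y^2=x^3+(t^3+1)^3f(t)$ has rank at least $68$ over $\CC(t)$.

\section{Specializations}\label{s:special}

Although we found our points analytically, they are defined over a number
field, and so they can be specialized. We use Silverman's theorem
\cite{silverman}: for a nonconstant elliptic curve over the function field of
a curve $\cB$ over a number field $N$, specialization of points is injective
at all but finitely many points of $\cB(N)$.

\begin{proposition}\label{p:special}\sl
There is a number field $N$ such that $\cE_f$ has rank at least $76$ over
$N(t)$, and such that $y^2=x^3+f(t_0)$ has rank at least $144$ over $N$ for
infinitely many $t_0\in N$.
\end{proposition}

\begin{proof}
The function $f$ has simple zeros on $\cB$, so $\cE_f$ is nonconstant over
$\CC(\cB)$, and its group of points is finitely generated. The automorphisms
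of $\CC$ act on this countable group. A point not defined over
$\overline\QQ(\cB)$ would have an uncountable orbit, so all the points are
defined over $N(\cB)$ for some number field $N$. This proves the first claim.
Enlarge $N$ so that $\cB(N)$ is infinite, and apply Silverman's theorem to
obtain the second.
\end{proof}

\section{Conclusions}

Every point we have used is derived from a flat triangle or quadrilateral by
symmetries and the group law. The polygon identity supplies spaces of
dimension $2$ and $3$. The commutation rule (\ref{e:comm}) multiplies each
dimension by $6$, and rotations provide three independent copies of the first
space and two of the second. Passing to the symmetric part leaves
$$8+6+6+18=38$$
dimensions, which is rank $76$.

Our bounds are lower bounds only; we have not determined the exact rank of
$\cE_f$. Like Shioda's curve, it has $j$-invariant $0$, and the construction
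says nothing about curves whose $j$-invariant varies with $t$. Nor does it
decide whether ranks over $\CC(t)$ are bounded. The factor $6$ is the order
of the automorphism group of a Mordell curve, and no elliptic curve in
characteristic zero has a larger one.

\begin{thebibliography}{99}

\bibitem{c-m-t} J.~Chahal, M.~Meijer, and J.~Top, Sections on certain $j=0$
elliptic surfaces, \emph{Comment. Math. Univ. St. Pauli} 49 (2000), 79--89.

\bibitem{heijne} B.~Heijne, The maximal rank of elliptic Delsarte surfaces,
\emph{Math. Comp.} 81 (2012), 1111--1130.

\bibitem{lang-neron} S.~Lang and A.~N\'eron, Rational points of abelian
varieties over function fields, \emph{Amer. J. Math.} 81 (1959), 95--118.

\bibitem{m-r-r} F.~M. Maley, D.~P. Robbins, and J.~Roskies, On the areas of
cyclic and semicyclic polygons, \emph{Adv. in Appl. Math.} 34 (2005),
669--689.

\bibitem{mumford} D.~Mumford, On the equations defining abelian varieties~I,
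\emph{Invent. Math.} 1 (1966), 287--354.

\bibitem{oguiso-shioda} K.~Oguiso and T.~Shioda, The Mordell--Weil lattice of
a rational elliptic surface, \emph{Comment. Math. Univ. St. Pauli} 40 (1991),
83--99.

\bibitem{schuett-shioda} M.~Sch\"utt and T.~Shioda, \emph{Mordell--Weil
Lattices}, Springer, 2019.

\bibitem{shioda} T.~Shioda, Some remarks on elliptic curves over function
fields, \emph{Ast\'erisque} 209 (1992), 99--114.

\bibitem{silverman} J.~H. Silverman, Heights and the specialization map for
families of abelian varieties, \emph{J. Reine Angew. Math.} 342 (1983),
197--211.

\bibitem{silverman-towers} J.~H. Silverman, The rank of elliptic surfaces in
unramified abelian towers, \emph{J. Reine Angew. Math.} 577 (2004), 153--169.

\bibitem{stiller} P.~F. Stiller, The Picard numbers of elliptic surfaces with
many symmetries, \emph{Pacific J. Math.} 128 (1987), 157--189.

\bibitem{tate-shafarevich} J.~Tate and I.~R. Shafarevich, The rank of elliptic
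curves, \emph{Dokl. Akad. Nauk SSSR} 175 (1967), 770--773.

\bibitem{ulmer} D.~Ulmer, Elliptic curves with large rank over function
fields, \emph{Ann. of Math.} 155 (2002), 295--315.

\bibitem{w-w} E.~T. Whittaker and G.~N. Watson, \emph{A Course of Modern
Analysis}, 4th ed., Cambridge University Press, 1927.

\end{thebibliography}

\end{document}
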